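\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\hV}{\widehat V}
\newcommand{\hM}{\widehat M}
\newcommand{\hf}{\hat f}
\newcommand{\mh}{\hat m}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Ergodicity of stable foliations on infinite regular covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

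\begin{abstract}
We study the stable foliation of a hyperbolic system lifted to an arbitrary regular cover. For a closed manifold of variable negative curvature, we prove that the horospherical foliation of the cover is ergodic for the Liouville measure if and only if almost every geodesic escapes sublinearly. In particular, it is ergodic whenever the deck group is polycyclic or has subexponential growth; this was known for nilpotent groups. The proof rests on a Hopf argument which needs no recurrence and applies to every ergodic measure of a $C^2$ diffeomorphism. It also yields a necessary and sufficient condition for accessible lifts of Anosov flows and of center bunched partially hyperbolic diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

On a closed manifold, the ergodic theory of stable foliations is classical. The horospherical foliation of a closed negatively curved manifold is ergodic: a measurable union of leaves has either zero or full Liouville measure. More generally, for an ergodic measure of a $C^2$ diffeomorphism, the measurable unions of stable manifolds and the measurable unions of unstable manifolds form the same $\sigma$-algebra up to null sets, namely the Pinsker algebra \cite{LY}. Both statements can fail once the system is lifted to an infinite cover, as the universal cover shows. The lift is usually dissipative, so neither the ergodic theorem nor inducing is available. Nevertheless, its stable foliation may be ergodic, and one would like to know for which covers this happens.

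For regular covers of closed \emph{hyperbolic} surfaces, the answer is due to Kaimanovich \cite{Kai}: the horocycle flow is ergodic if and only if the cover carries no non-constant bounded harmonic function. This uses the fact that the visual measure at infinity is the harmonic measure. In variable curvature, ergodicity has been obtained under algebraic assumptions on the deck group. After the work of Babillot and Ledrappier \cite{BL} on Abelian covers of hyperbolic manifolds, Abelian covers in variable curvature were treated by Pollicott \cite{Pol}, and nilpotent covers by Hamenst\"adt \cite{Ham} and Coud\`ene \cite{Cou03}; see also \cite[Chapter 11]{PPS}. The classification theorems of \cite{LS,Led} hold on every regular cover. They describe the ergodic measures in terms of extremal conformal densities, but do not say when a given density is extremal. To our knowledge, the problem has remained open in variable curvature even for polycyclic groups and for groups of intermediate growth.

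In this paper, we solve it for all regular covers: the horospherical foliation is ergodic exactly when geodesics have zero rate of escape. The main step has nothing to do with curvature. We attach to a lifted diffeomorphism an entropy $h_G$, which measures the uncertainty about the sheet that an orbit reaches after $n$ steps. We show that, if $h_G=0$, then the stable and unstable $\sigma$-algebras of the lift coincide. This takes the place of recurrence in the Hopf argument, and accessibility then forces both algebras to be trivial. Conversely, ergodicity of the stable foliation produces an invariant mean on the deck group, from which we deduce that $h_G=0$.

Our criteria are modelled on those for the triviality of the Poisson boundary of a random walk, in terms of entropy \cite{Der,KV} and of speed \cite{Var,KL}. Here, however, the increments are only stationary, and in general there is no Markov coding. The entropy computation adapts that of Rokhlin and Sinai \cite{RS}; for earlier work on tail fields of stationary sums in Abelian groups, see \cite{BdH,PT}. The converse adapts a construction of homomorphisms due to Erschler and Karlsson \cite{EK}.

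\subsection{Organization of the paper}
Section \ref{sec:results} contains the definitions and the three main theorems. In Section \ref{sec:technical}, we prove an abstract result on cocycles of zero entropy. Section \ref{sec:partitions} provides the partitions needed to apply it to a diffeomorphism, and Section \ref{sec:means} draws the consequences of ergodicity for the deck group. Theorems \ref{thm:C}, \ref{thm:B} and \ref{thm:A} are proved, in this order, in Sections \ref{sec:C}, \ref{sec:B} and \ref{sec:A}.

\section{Statement of the main results}\label{sec:results}

\subsection{Lifted systems and their stable sets}

Let $V$ be a closed connected Riemannian manifold, and let $p\colon\hV\to V$ be a connected regular cover with deck group $G$, equipped with the lifted metric. The group $G$ is finitely generated. Let $f$ be a $C^2$ diffeomorphism of $V$ and let $\hf$ be a lift of $f$ which commutes with $G$; for instance, $\hf$ may be the time-one map of a lifted flow. We fix an $f$-invariant Borel probability measure $m$ and denote by $\mh$ its $G$-invariant lift. Measures are completed, and $\sigma$-algebras are compared up to null sets.

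The \emph{stable set} of $\hx\in\hV$ is
\[
W^s(\hx)=\Big\{\hy\in\hV : \limsup_{n\to\infty}\frac1n\log\dist(\hf^n\hx,\hf^n\hy)<0\Big\}.
\]
The \emph{unstable set} $W^u(\hx)$ is the stable set for $\hf^{-1}$, and the same definitions apply in $V$. Almost everywhere, these are the Pesin manifolds. For the time-one map of an Anosov flow they are the strong stable and strong unstable leaves, and for a geodesic flow in negative curvature the stable sets form the \emph{horospherical foliation}.

Let $\cS$ be the $\sigma$-algebra of sets which agree, up to a null set, with a measurable union of stable sets. A measurable function is $\cS$-measurable if and only if its restriction to some set of full measure is constant along stable sets. Define $\cU$ in the same way using unstable sets. Both algebras are invariant under $G$ and $\hf^{\pm1}$. The stable foliation is \emph{ergodic} if $\cS$ is trivial, that is, if it contains only null sets and their complements. For a flow, the \emph{weak} stable foliation is ergodic if every flow-invariant $\cS$-measurable function is constant.

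\subsection{Entropy, speed and winding}

Choose a Borel section $s\colon V\to\hV$ of $p$ with relatively compact image, and identify $V\times G$ with $\hV$ by $(x,g)\mapsto g\,s(x)$. We call $g$ the \emph{$G$-coordinate}. There is a function $c\colon V\to G$ with finitely many values such that, for $n\geq0$,
\[
\hf^n(x,g)=(f^nx,\ g\,c_n(x)),\qquad\text{where}\qquad c_n(x)=c(x)\,c(fx)\cdots c(f^{n-1}x).
\]
Let $H(c_n)$ be the Shannon entropy of the distribution of $c_n$ under $m$. This sequence is subadditive, and the \emph{entropy of the cover} is
\[
h_G=\lim_{n\to\infty}\frac1n H(c_n).
\]
Changing $s$ changes $H(c_n)$ by a bounded amount, so $h_G$ does not depend on $s$. It takes the same value for $\hf^{-1}$, whose cocycle is $(c_n\circ f^{-n})^{-1}$.

For a finite symmetric generating set $\Sigma$ of $G$, with word length $|\cdot|_\Sigma$, the \emph{speed} is
\[
\ell_\Sigma=\lim_{n\to\infty}\frac1n\int_V|c_n|_\Sigma\diff m .
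\]
By Kingman's theorem and the \v{S}varc--Milnor lemma, $\ell_\Sigma=0$ if and only if $\dist(\hx,\hf^n\hx)=o(n)$ almost everywhere. We then say that $\hf$ has \emph{zero speed}. The weights $\frac12(2\#\Sigma)^{-|g|_\Sigma}$ have sum at most one, so Gibbs' inequality gives
\begin{equation}\label{eq:hl}
h_G\leq \log(2\#\Sigma)\cdot\ell_\Sigma .
\end{equation}
Finally, let $\pi\colon G\to\Z^r$ be the projection onto the Abelianization modulo torsion. The \emph{winding vector} is $w=\int_V\pi(c)\diff m\in\R^r$.

\subsection{Accessibility}

Suppose that $f$ is partially hyperbolic, as is the time-one map of an Anosov flow. Its strong stable and strong unstable foliations lift to $\hV$. The lift $\hf$ is \emph{accessible} if any two points of $\hV$ can be joined by a path made of finitely many arcs, each contained in a leaf of one of these foliations. We refer to \cite{BW} for the definitions of partial hyperbolicity and center bunching. A \emph{Gibbs measure} of a transitive Anosov flow is the equilibrium state of a H\"older potential.

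\subsection{Criteria for ergodicity}

Our main result concerns geodesic flows. It applies in particular to the Liouville measure and to the Bowen--Margulis measure.

\begin{bigthm}\label{thm:A}
Let $M$ be a smooth closed connected manifold of negative sectional curvature, let $\hM\to M$ be a connected regular cover with deck group $G$, and let $m$ be a Gibbs measure on $T^1M$ which is invariant under $v\mapsto -v$. The horospherical foliation of $T^1\hM$ is ergodic for $\mh$ if and only if $\mh$-almost every geodesic $\sigma$ in $\hM$ satisfies
\[
\lim_{t\to\infty}\frac1t\dist(\sigma(0),\sigma(t))=0 .
\]
Moreover:
\begin{enumerate}
\item it is ergodic if $G$ has subexponential growth, and it is not ergodic if $G$ is non-amenable;
\item if $G$ embeds in $\GL_d(\Q)$, it is ergodic if and only if $G$ is virtually solvable; in particular, it is ergodic for every virtually polycyclic $G$;
\item if $G=(\Z/2\Z)\wr Q$, it is ergodic if and only if the geodesic flow on the intermediate cover with deck group $Q$ is conservative.
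\end{enumerate}
\end{bigthm}

Every finitely generated group is the deck group of a cover of a closed surface of large genus. Taking $Q=\Z^3$ and a hyperbolic metric, for which the flow is dissipative \cite{Ree}, we see from (3) that amenability alone is not enough.

Without the symmetry $v\mapsto-v$, speed has to be replaced by entropy. The criterion then holds for a much larger class of systems.

\begin{bigthm}\label{thm:B}
Assume that we are in one of the following cases:
\begin{enumerate}
\item[(a)] $f$ and $\hf$ are the time-one maps of a smooth transitive Anosov flow and of its lift, and $m$ is a Gibbs measure;
\item[(b)] $f$ is a $C^2$ center bunched partially hyperbolic diffeomorphism, and $m$ is an invariant volume.
\end{enumerate}
If $\hf$ is accessible, then $\cS$ is trivial if and only if $h_G=0$. In case \textup{(a)}, these conditions are also equivalent to the ergodicity of the weak stable foliation.
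\end{bigthm}

Both theorems follow from a statement with no hyperbolicity assumption.

\begin{bigthm}\label{thm:C}
Let $f$ be any $C^2$ diffeomorphism with a lift $\hf$ commuting with $G$, and let $m$ be ergodic.
\begin{enumerate}
\item If $h_G=0$, then $\cS=\cU$.
\item If every $\hf$-invariant $\cS$-measurable function is constant, then $G$ is amenable and $h_G=0$. If in addition $w=0$, then $\hf$ has zero speed.
\end{enumerate}
Consequently, $\cS$ is trivial if and only if $\cU$ is trivial, and this happens if and only if $h_G=0$ and $\cS\cap\cU$ is trivial.
\end{bigthm}

\noindent\textbf{Remark.}
The results closest to Theorem \ref{thm:A} are \cite{Ham,Cou03}, where $G$ is nilpotent, and \cite{Kai}, where the curvature is constant. Connell and Muchnik \cite{CM} realize the boundary measure of a Gibbs state as the Poisson boundary of a random walk on $\pi_1(M)$. This turns ergodicity of the \emph{weak} stable foliation of a geodesic flow into the Liouville property of an auxiliary walk on $G$, and offers another approach to that case. It is not available in the generality of Theorems \ref{thm:B} and \ref{thm:C}. For the trivial cover, Theorem \ref{thm:C}(1) is contained in \cite{LY}, and Theorem \ref{thm:B}(b) is the Kolmogorov property proved in \cite{BW}. We do not decide whether, in variable curvature, the condition in Theorem \ref{thm:A} is equivalent to the absence of non-constant bounded harmonic functions on $\hM$.

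\section{A technical result on cocycles of zero entropy}\label{sec:technical}

In this section, $T$ is an invertible measure preserving transformation of a standard probability space $(X,m)$, with finite entropy $h$. We identify a measurable partition with the $\sigma$-algebra it defines. For a finite partition $\gamma$ and a $\sigma$-algebra $\mathcal A$, we write
\[
\gamma_a^b=\bigvee_{j=a}^bT^{-j}\gamma,\qquad \gamma^-=\gamma_{-\infty}^{-1},\qquad I(\gamma;\mathcal A)=H(\gamma)-H(\gamma\mid\mathcal A).
\]
The mutual information $I$ is increasing in both arguments. Let $c\colon X\to G$ be a measurable function with finitely many values, define $c_n$ as before, and let $\sigma(c_n)$ be the partition into its level sets.

\begin{theorem}\label{thm:technical}
Assume that $H(c_n)=o(n)$. Let $\xi,\zeta$ and $\cT$ be $\sigma$-algebras such that
\begin{enumerate}
\item $T^{-1}\xi\subset\xi$ and $H(\xi\mid T^{-1}\xi)=h$;
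\item $\cT\subset\xi\vee\beta$ for some countable partition $\beta$;
\item $\cT\vee\sigma(c_n)=T^{-n}\cT\vee\sigma(c_n)$ for all $n\geq1$;
\item $\zeta\vee\sigma(c)\subset T^{-1}\zeta$, and $\bigvee_{n\geq0}T^{-n}\zeta$ is the full $\sigma$-algebra.
\end{enumerate}
Then $\cT\subset\zeta$.
\end{theorem}

We keep these assumptions until the end of the section. Note that $\beta$ may have infinite entropy.

\begin{lemma}\label{lem:information}
For every finite partition $\gamma$, we have $I(\gamma_0^{n-1};\cT)=o(n)$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. By (1), there is a finite partition $\alpha\subset\xi$ with $H(\alpha\mid T^{-1}\xi)\geq h-\varepsilon$. For $0\leq j<n$ we have $\alpha_{j+1}^{n-1}\vee T^{-n}\xi\subset T^{-j-1}\xi$, so
\[
H(\alpha_0^{n-1}\mid T^{-n}\xi)=\sum_{j=0}^{n-1}H(T^{-j}\alpha\mid\alpha_{j+1}^{n-1}\vee T^{-n}\xi)\geq n(h-\varepsilon).
\]
With $\delta=\gamma\vee\alpha$, it follows that
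\[
I(\gamma_0^{n-1};T^{-n}\xi)\leq I(\delta_0^{n-1};T^{-n}\xi)\leq H(\delta_0^{n-1})-n(h-\varepsilon)\leq\varepsilon n+o(n).
\]
Let $\beta'$ be a finite partition obtained from $\beta$ by merging atoms of total measure at most $\varepsilon$ into a single atom $R$. Conditioning further on $T^{-n}\beta'$ lowers the entropy of $\gamma_0^{n-1}$ by at most $H(\beta')$. The algebras $T^{-n}(\xi\vee\beta')$ and $T^{-n}(\xi\vee\beta)$ agree outside $T^{-n}R$, so passing from the first to the second lowers it by at most $\varepsilon n\log\#\gamma$. By (3) and (2), we have $\cT\subset T^{-n}(\xi\vee\beta)\vee\sigma(c_n)$. Therefore
\[
I(\gamma_0^{n-1};\cT)\leq\varepsilon n+o(n)+H(\beta')+\varepsilon n\log\#\gamma+H(c_n).
\]
Since $H(c_n)=o(n)$ and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:independent}
Let $\gamma$ be a finite partition which refines $\sigma(c)$. Every bounded $\cT$-measurable function $\varphi$ satisfies $\mathbb E(\varphi\mid\gamma_{-\infty}^{\infty})=\mathbb E(\varphi\mid\gamma^-)$.
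\end{lemma}

\begin{proof}
The function $c_j$ is $\gamma_0^{j-1}$-measurable, so (3) gives
\begin{equation}\label{eq:shift}
\gamma_0^{j-1}\vee\cT=\gamma_0^{j-1}\vee T^{-j}\cT .
\end{equation}
By the chain rule, \eqref{eq:shift} and the invariance of $m$,
\[
H(\gamma_0^{n-1}\mid\cT)=\sum_{j=0}^{n-1}H(T^{-j}\gamma\mid\gamma_0^{j-1}\vee T^{-j}\cT)=\sum_{j=0}^{n-1}H(\gamma\mid\gamma_{-j}^{-1}\vee\cT).
\]
The summands converge to $H(\gamma\mid\gamma^-\vee\cT)$. By Lemma \ref{lem:information}, the left hand side is $nH(\gamma\mid\gamma^-)+o(n)$. Hence $H(\gamma\mid\gamma^-\vee\cT)=H(\gamma\mid\gamma^-)$. Using \eqref{eq:shift} once more, we obtain
\[
H(\gamma_0^{n-1}\mid\gamma^-\vee\cT)=\sum_{j=0}^{n-1}H(T^{-j}\gamma\mid\gamma_{-\infty}^{j-1}\vee T^{-j}\cT)=nH(\gamma\mid\gamma^-)=H(\gamma_0^{n-1}\mid\gamma^-).
\]
Thus $\gamma_0^{n-1}$ and $\cT$ are conditionally independent given $\gamma^-$, that is, $\mathbb E(\varphi\mid\gamma_{-\infty}^{n-1})=\mathbb E(\varphi\mid\gamma^-)$. Now let $n\to\infty$.
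\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
By (4), there is an increasing sequence of finite partitions $\gamma_k$ which refine $\sigma(c)$ and generate $T^{-1}\zeta$. For $j\geq1$ we have $T^j\gamma_k\subset T^{j-1}\zeta\subset\zeta$, so $(\gamma_k)^-\subset\zeta$. The algebras $(\gamma_k)_{-\infty}^\infty$ increase to the full $\sigma$-algebra, again by (4). By Lemma \ref{lem:independent} and martingale convergence, every bounded $\cT$-measurable function $\varphi$ is the limit of the $\zeta$-measurable functions $\mathbb E(\varphi\mid(\gamma_k)^-)$.
\end{proof}

\section{Partitions and fundamental domains}\label{sec:partitions}

We return to the setting of Section \ref{sec:results}. The partitions below were constructed by Ledrappier and Strelcyn \cite[Proposition 3.1]{LSt}. The entropy formula is due to Ledrappier and Young \cite[\S3.1 and Corollary 5.3]{LY}.

\begin{theorem}\label{thm:LY}
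If $m$ is ergodic, there is a measurable partition $\xi$ of $V$ such that
\begin{enumerate}
\item $\xi$ refines $f^{-1}\xi$, and $\bigvee_{n\geq0}f^n\xi$ is the partition into points;
\item for almost every $x$, the sets $f^{-n}(\xi(f^nx))$, $n\geq0$, increase to $W^s(x)$;
\item $H(\xi\mid f^{-1}\xi)=h_m(f)<\infty$.
\end{enumerate}
\end{theorem}

If $m$ has no negative Lyapunov exponent, then almost all stable sets are points, $h_m(f)=0$, and one takes the partition into points. We denote by $\eta$ the partition given by the theorem for $f^{-1}$.

\begin{lemma}\label{lem:bijection}
For every $\hx\in\hV$, the map $p$ is a bijection from $W^s(\hx)$ onto $W^s(p\hx)$.
\end{lemma}

\begin{proof}
Let $L\geq1$ be a Lipschitz constant for $\hf$, and choose $\varepsilon>0$ so that distinct points of a fiber of $p$ are more than $2\varepsilon$ apart. Since $\hf$ permutes the fibers, $p$ is injective on $W^s(\hx)$.

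Let $x=p\hx$ and $y\in W^s(x)$. Choose $n$ such that $\dist(f^kx,f^ky)<\varepsilon/L$ for $k\geq n$, and let $\hy$ be the lift of $y$ for which $\hf^n\hy$ is nearest to $\hf^n\hx$. If $\hf^k\hy$ is the lift of $f^ky$ nearest to $\hf^k\hx$, then $\dist(\hf^{k+1}\hx,\hf^{k+1}\hy)<\varepsilon$, and so the same holds at time $k+1$. Hence $\dist(\hf^k\hx,\hf^k\hy)=\dist(f^kx,f^ky)$ for all $k\geq n$, and $\hy\in W^s(\hx)$.
\end{proof}

\begin{lemma}\label{lem:section}
The section $s$ can be chosen so that the following holds for every $\hx$ lying over a set of full measure. If $\hy\in W^s(\hx)$, then $\hf^n\hx$ and $\hf^n\hy$ have the same $G$-coordinate for all large $n$. If $\hy\in W^u(\hx)$, the same is true of $\hf^{-n}\hx$ and $\hf^{-n}\hy$.
\end{lemma}

\begin{proof}
Cover $V$ by finitely many open balls $B(z_i,\rho_i)$ whose radii are smaller than the injectivity radius. The function $\rho\mapsto m(B(z_i,\rho))$ is monotone. After increasing $\rho_i$ slightly, we may assume that it is differentiable at $\rho_i$. If $Z$ is the union of the boundary spheres, the $\varepsilon$-neighborhood of $Z$ then has measure $O(\varepsilon)$.

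Choose a continuous section $s_i$ over each ball, and let $s(x)=s_i(x)$ for the least $i$ with $x\in B(z_i,\rho_i)$. The $G$-coordinate is locally constant outside $p^{-1}Z$. By the Borel--Cantelli lemma, almost every $x$ satisfies $\dist(f^nx,Z)>n^{-2}$ for large $|n|$. For such $n$ and any lift $\hx$ of $x$, the $G$-coordinate is constant on the ball of radius $n^{-2}$ around $\hf^n\hx$. Since the orbits in the statement approach each other exponentially fast, the lemma follows.
\end{proof}

From now on, $s$ is chosen in this way.

\section{Invariant means and speed}\label{sec:means}

We need the following form of an observation of Coud\`ene \cite{Cou07}.

\begin{lemma}\label{lem:weak}
Let $(F_N)$ be a uniformly bounded sequence of measurable functions on $\hV$. Assume that $F_N(\hx)-F_N(\hy)\to0$ for almost every $\hx$ and every $\hy\in W^s(\hx)$. Then every weak-$*$ cluster point of $(F_N)$ in $L^\infty(\mh)$ is $\cS$-measurable.
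\end{lemma}

\begin{proof}
Let $F$ be a cluster point, and let $\mu$ be a probability measure equivalent to $\mh$. For each $k$, the function $F$ lies in the weak closure of $\{F_N:N\geq k\}$ in $L^2(\mu)$, and hence in its closed convex hull. We can therefore find convex combinations $F_k'$ of $\{F_N:N\geq k\}$ with $\|F_k'-F\|_{L^2(\mu)}\leq2^{-k}$. They converge to $F$ almost everywhere, and they satisfy the same assumption as the $F_N$. So $F$ is constant along stable sets on a set of full measure.
\end{proof}

In the rest of this section, we assume one of the following:
\begin{itemize}
\item[(E)] every $\hf$-invariant $\cS$-measurable function is constant;
\item[(E$'$)] $\hf$ is the time-one map of the lift $\hat\phi_t$ of a smooth flow preserving $m$, and the weak stable foliation is ergodic.
\end{itemize}

\begin{proposition}\label{prop:character}
The group $G$ is amenable. For every finite symmetric generating set $\Sigma$, there is a homomorphism $\chi\colon G\to\R$ such that
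\[
|\chi(g)|\leq|g|_\Sigma\quad\text{for all }g\in G,\qquad\text{and}\qquad \ell_\Sigma=\int_V\chi(c)\diff m.
\]
\end{proposition}

\begin{proof}
Assume (E), and fix a non-principal ultrafilter $\omega$ on $\mathbb N$. We regard $\psi\in\ell^\infty(G)$ as a function on $\hV$ through the $G$-coordinate. Let $\bar\psi$ be the weak-$*$ limit along $\omega$ of
\[
A_N\psi=\frac1N\sum_{n=0}^{N-1}\psi\circ\hf^n .
\]
It is $\hf$-invariant, and it is $\cS$-measurable by Lemmas \ref{lem:section} and \ref{lem:weak}. Hence it is a constant, which we call $\Lambda(\psi)$. The functional $\Lambda$ is linear and positive, with $\Lambda(1)=1$. It is invariant under left translations, because deck transformations preserve $\mh$ and commute with $A_N$. Thus $G$ is amenable.

For $a\in G$, let $\psi_a(g)=|ag|_\Sigma-|g|_\Sigma$ and $\chi(a)=\Lambda(\psi_a)$. We have $|\psi_a|\leq|a|_\Sigma$ and $\psi_{ab}(g)=\psi_a(bg)+\psi_b(g)$, so $\chi$ is a homomorphism with the required bound. Put $L(n)=\int|c_n|_\Sigma\diff m$ and $B_a=\{x:c(f^{-1}x)=a\}$. Since $c_{n+1}(f^{-1}x)=c(f^{-1}x)\,c_n(x)$, we have
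\begin{equation}\label{eq:increment}
L(n+1)-L(n)=\sum_{a}\int_{B_a}\psi_a(c_n(x))\diff m(x)=\sum_a\int_{B_a\times\{e\}}\psi_a\circ\hf^n\diff\mh,
\end{equation}
where the sums are finite. Averaging over $0\leq n<N$ and taking the limit along $\omega$ gives $\ell_\Sigma=\sum_am(B_a)\chi(a)=\int\chi(c)\diff m$.

Under (E$'$), we use the averages $\frac1N\int_0^N\psi\circ\hat\phi_t\diff t$ instead. Their limit along $\omega$ is $\int_0^1\bar\psi\circ\hat\phi_t\diff t$, which is flow-invariant. It is also $\cS$-measurable, because the bounded $\cS$-measurable functions form a weak-$*$ closed, flow-invariant subspace. So it is a constant $\Lambda(\psi)$, and $\chi$ is defined as before. Let $c_t(x)$ be the $G$-coordinate of $\hat\phi_t(x,e)$. Then \eqref{eq:increment} holds with a real $t\geq0$ in place of $n$, and $L(t)-L(\lfloor t\rfloor)$ is bounded. Averaging over $t\in[0,N]$ gives the same formula for $\ell_\Sigma$.
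\end{proof}

If $w\neq0$, the speed is positive. We can still show that the entropy vanishes, by adding a single generator which points far in the direction of $w$.

\begin{proposition}\label{prop:zero}
We have $h_G=0$. If $w=0$, then $\hf$ has zero speed.
\end{proposition}

\begin{proof}
A homomorphism $\chi\colon G\to\R$ has the form $\lambda\circ\pi$ for a linear form $\lambda$ on $\R^r$, and $\int\chi(c)\diff m=\lambda(w)$. The second claim therefore follows from Proposition \ref{prop:character}.

For the first, fix $\Sigma$ such that $\pi(\Sigma)$ contains the standard basis $e_1,\dots,e_r$ of $\Z^r$. Given $K\geq1$, choose $g_K\in G$ with $\|\pi(g_K)-Kw\|_\infty\leq1$, and let $\Sigma_K=\Sigma\cup\{g_K^{\pm1}\}$. Proposition \ref{prop:character}, applied to $\Sigma_K$, gives a linear form $\lambda$ with $|\lambda(e_i)|\leq1$, $|\lambda(\pi(g_K))|\leq1$ and $\ell_{\Sigma_K}=\lambda(w)$. Hence $\ell_{\Sigma_K}\leq(1+r)/K$. By \eqref{eq:hl},
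\[
h_G\leq\log(2\#\Sigma+4)\cdot\frac{1+r}{K},
\]
and we let $K\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

Part (2) is contained in Propositions \ref{prop:character} and \ref{prop:zero}. We prove part (1), so assume that $h_G=0$. Define
\[
\cT=\{s^{-1}A:A\in\cS\}\qquad\text{and}\qquad\zeta=\eta\vee\bigvee_{n\geq1}f^n\sigma(c),
\]
where $\xi$ and $\eta$ are as in Section \ref{sec:partitions}.

\begin{lemma}\label{lem:inclusion}
We have $\cT\subset\zeta$.
\end{lemma}

\begin{proof}
We check the assumptions of Theorem \ref{thm:technical} for $T=f$. Assumptions (1) and (4) follow from Theorem \ref{thm:LY}, applied to $f$ and to $f^{-1}$ respectively.

For (2), the measurable selection theorem gives a measurable map $\tau\colon V\to V$ which is constant on the atoms of $\xi$ and satisfies $\tau(x)\in\xi(x)\subset W^s(x)$ almost everywhere. By Lemma \ref{lem:bijection}, for almost every $x$ there is a unique $b(x)\in G$ with
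\[
s(x)\in W^s\big(b(x)\,s(\tau(x))\big).
\]
The function $b$ is measurable, since belonging to the same stable set is a Borel relation. Let $\beta$ be the partition into its level sets. Outside a null set, $s$ maps each atom of $\xi\vee\beta$ into a single stable set. So $\cT\subset\xi\vee\beta$.

For (3), suppose that $c_n(x)=g$. Then $\hf^ns(x)=g\,s(f^nx)$, so for every $A\subset\hV$ we have
\[
s(x)\in A\quad\Longleftrightarrow\quad s(f^nx)\in g^{-1}\hf^nA .
\]
The map $A\mapsto g^{-1}\hf^nA$ is a bijection of $\cS$. Hence $\cT$ and $f^{-n}\cT$ have the same trace on each level set of $c_n$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $F$ be a bounded $\cS$-measurable function. For $n\geq0$ and $g\in G$, the function $F\circ\hf^n\circ g$ is also $\cS$-measurable. By Lemma \ref{lem:inclusion}, the functions
\[
F_{n,g}(x)=F(\hf^n(x,g))
\]
are $\zeta$-measurable. Choose an $f$-invariant set $E\subset V$ of full measure on which all the $F_{n,g}$ are constant along atoms of $\zeta$, and on which Lemma \ref{lem:section} and Theorem \ref{thm:LY}(2) for $\eta$ hold.

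Let $\hx$ and $\hy$ lie in the same unstable set, over points $x,y\in E$. There is $n$ such that $f^{-n}y\in\eta(f^{-n}x)$ and such that, for all $k\geq n$, the points $\hf^{-k}\hx$ and $\hf^{-k}\hy$ have the same $G$-coordinate $g_k$. For $k>n$ this gives
\[
c(f^{-k}x)=g_k^{-1}g_{k-1}=c(f^{-k}y).
\]
So $f^{-n}x$ and $f^{-n}y$ lie in the same atom of $\zeta$, and
\[
F(\hx)=F_{n,g_n}(f^{-n}x)=F_{n,g_n}(f^{-n}y)=F(\hy).
\]
This proves $\cS\subset\cU$. The entropy $h_G$ is the same for $\hf^{-1}$, so the opposite inclusion holds as well. The last sentence of the theorem follows by applying (1) and (2) to $\hf$ and $\hf^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

In view of Theorem \ref{thm:C}, the only missing ingredient is the following.

\begin{proposition}\label{prop:joint}
Under the assumptions of Theorem \ref{thm:B}, the algebra $\cS\cap\cU$ is trivial.
\end{proposition}

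Let $F\colon\hV\to[0,1]$ be measurable for both $\cS$ and $\cU$. We show that it is constant in each of the two cases.

\subsection{Anosov flows}

We smooth $F$ along the flow, as in \cite{Bab}. Gibbs measures have full support and local product structure, see \cite{Hay}. This means that every point of $\hV$ has a neighborhood $\Psi(D^u\times D^s\times(-\varepsilon,\varepsilon))$, where $D^u$ and $D^s$ are discs, $\Psi(y,z,t)=\hat\phi_t\Psi(y,z,0)$ for all $t\in\R$, and
\begin{itemize}
\item $\Psi$ restricts to a homeomorphism onto this neighborhood, under which $\mh$ is equivalent to $\mu^u\times\mu^s\times\mathrm{Leb}$ for some finite measures $\mu^u$ and $\mu^s$;
\item the local strong stable leaves are given by fixing $y$ and $t$;
\item the local strong unstable leaves are given by fixing $z$ and $t-\Delta(y,z)$, for a continuous function $\Delta$.
\end{itemize}
By Fubini's theorem, there are bounded measurable functions $P$ and $R$ such that
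\[
F(\Psi(y,z,t))=P(y,t)=R(z,t-\Delta(y,z))
\]
almost everywhere on $D^u\times D^s\times\R$.

Let $\kappa\in C_c(\R)$ and $F_\kappa=\int\kappa(t)\,F\circ\hat\phi_t\diff t$. The same identities hold for $F_\kappa$, with functions $P_\kappa$ and $R_\kappa$ which are continuous in their second variable. Choosing a typical $z_0$, we get
\[
F_\kappa(\Psi(y,z,t))=R_\kappa(z_0,t-\Delta(y,z_0))
\]
almost everywhere. The right hand side is continuous and is constant on local strong stable leaves. Choosing a typical $y_0$, we also get
\[
F_\kappa(\Psi(y,z,t))=P_\kappa(y_0,t-\Delta(y,z)+\Delta(y_0,z))
\]
almost everywhere. Here the right hand side is continuous and is constant on local strong unstable leaves.

Since $\mh$ has full support, all these continuous versions agree where their domains overlap. They define a continuous function on $\hV$ which is constant along both foliations, and hence constant by accessibility. Letting $\kappa$ run through an approximate identity, we conclude that $F$ is constant.

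\subsection{Partially hyperbolic diffeomorphisms}

We use the following case of a theorem of Avila, Santamaria and Viana, which builds on \cite{BW}. A \emph{stable holonomy} on a continuous fiber bundle over $V$ is a family of homeomorphisms $h_{x,y}$ between the fibers over points of the same strong stable leaf, such that $h_{x,x}$ is the identity, $h_{y,z}\circ h_{x,y}=h_{x,z}$, and $h_{x,y}(u)$ is jointly continuous for $x,y$ in a common local leaf. Unstable holonomies are defined likewise.

\begin{theorem}[{\cite[Theorem D]{ASV}}]\label{thm:ASV}
Let $f$ be a $C^2$ volume preserving, center bunched and accessible partially hyperbolic diffeomorphism of $V$. Consider a continuous fiber bundle over $V$ with compact metrizable fiber and with stable and unstable holonomies. If a measurable section is invariant under both holonomies on a set of full volume, then it agrees almost everywhere with a continuous section which is invariant under both holonomies everywhere.
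\end{theorem}

The map $f$ is accessible because $\hf$ is. Consider the bundle whose fiber over $x$ is $[0,1]^{p^{-1}(x)}$, with the product topology. It is trivial over every evenly covered open set. If $x$ and $y$ lie in the same strong stable or strong unstable leaf, the lifted leaves define a bijection from $p^{-1}(x)$ to $p^{-1}(y)$. These bijections induce holonomies, which are the identity in the local trivializations.

The strong leaves are contained in the sets $W^s$ and $W^u$. So the section $x\mapsto F|_{p^{-1}(x)}$ satisfies the assumptions of Theorem \ref{thm:ASV}. It follows that $F$ agrees almost everywhere with a function which is constant on every lifted strong leaf. As $\hf$ is accessible, $F$ is constant. This completes the proof of Proposition \ref{prop:joint}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We first check that $m$ is ergodic for $f$. The forward and backward Birkhoff averages of a continuous function on $V$ agree almost everywhere. Their common lift is measurable for $\cS\cap\cU$, so it is constant by Proposition \ref{prop:joint}, whose proof did not use ergodicity.

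By Theorem \ref{thm:C} and Proposition \ref{prop:joint}, the algebra $\cS$ is trivial if and only if $h_G=0$. In case (a), triviality of $\cS$ implies ergodicity of the weak stable foliation. The latter is (E$'$), which implies $h_G=0$ by Proposition \ref{prop:zero}.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

Let $V=T^1M$ and $\hV=T^1\hM$, and let $f$ and $\hf$ be the time-one maps of the geodesic flows. The geodesic flow of $M$ is a transitive contact Anosov flow. For such flows, nearby points are joined by short paths made of strong stable and strong unstable arcs \cite{KK}. These paths lift, so the accessibility classes in $\hV$ are open. Since $\hV$ is connected, $\hf$ is accessible and Theorem \ref{thm:B} applies.

\begin{lemma}\label{lem:flip}
We have $\int_V\chi(c)\diff m=0$ for every homomorphism $\chi\colon G\to\R$. In other words, $w=0$.
\end{lemma}

\begin{proof}
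By de Rham's theorem, there is a smooth function $u$ on $\hM$ with $u\circ g=u+\chi(g)$ for all $g\in G$. Its differential descends to $M$. We regard $u$ as a function on $\hV$. Then
\[
u(\hf s(v))-u(s(v))=\chi(c(v))+u(s(fv))-u(s(v)),
\]
and the left hand side is the integral of $\diff u$ along the geodesic segment from $v$ to $fv$. Since $u\circ s$ is bounded and $m$ is flow-invariant, integration gives $\int\chi(c)\diff m=\int\diff u(v)\diff m(v)$. The last integrand is odd in $v$, so the integral vanishes.
\end{proof}

If the horospherical foliation is ergodic, then $\hf$ has zero speed by Lemma \ref{lem:flip} and Theorem \ref{thm:C}(2). Conversely, zero speed gives $h_G=0$ by \eqref{eq:hl}, and hence ergodicity by Theorem \ref{thm:B}. This proves the main assertion.

If $G$ has subexponential growth, then $c_n$ takes $e^{o(n)}$ values, so $h_G=0$. Ergodicity implies amenability by Theorem \ref{thm:C}(2). This proves (1).

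\subsection{Linear groups}

Let $G\subset\GL_d(\Q)$. If the foliation is ergodic, then $G$ is amenable, and so it is virtually solvable by the Tits alternative.

Conversely, let $G$ be virtually solvable. By the Lie--Kolchin theorem, a subgroup $G'$ of finite index is upper triangular in some basis over a number field $k$. We may replace $M$ by its finite cover $G'\backslash\hM$. Indeed, the normalized lift of $m$ is again a Gibbs measure invariant under $v\mapsto-v$, and neither the foliation of $\hV$ nor the class of $\mh$ changes. So assume that $G=G'$, and let $\delta_1,\dots,\delta_d\colon G\to k^\times$ be the diagonal entries in this basis.

Fix an absolute value $|\cdot|_\nu$ on $k$. Each $\log|\delta_i|_\nu$ is a homomorphism, so Lemma \ref{lem:flip} and Birkhoff's theorem give
\[
\max_{1\leq i\leq d}\ \max_{0\leq j\leq n}\big|\log|\delta_i(c_j)|_\nu\big|=o(n)\qquad\text{almost everywhere.}
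\]
Expand the product $c_n$ in the triangular basis. Each entry is a sum of $O(n^{d-1})$ terms. Each term is a product of at most $d-1$ off-diagonal entries of values of $c$, and of at most $d$ ratios $\delta_i(c_l)/\delta_i(c_j)$ with $0\leq j\leq l\leq n$. Therefore, almost everywhere, all entries of $c_n$ have $\nu$-absolute value at most $e^{o(n)}$. The same bound holds in the original basis.

Since $G$ is finitely generated, it lies in $\GL_d(\Z[1/q])$ for some integer $q$. Let $\Pi$ consist of the usual absolute value of $\Q$ and the $l$-adic ones for the primes $l$ dividing $q$. Each of them extends to $k$. Fix $\varepsilon>0$, and let $E_n$ be the set of matrices over $\Z[1/q]$ whose entries are bounded by $e^{\varepsilon n}$ for every absolute value in $\Pi$. We have shown that $m(c_n\notin E_n)\to0$. The entries of the matrices in $E_n$ have a common denominator at most $e^{(\#\Pi-1)\varepsilon n}$, so $\#E_n\leq(3e^{\#\Pi\,\varepsilon n})^{d^2}$. Hence
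\[
H(c_n)\leq\log2+\log\#E_n+m(c_n\notin E_n)\cdot n\log\#c(V)\leq d^2\,\#\Pi\,\varepsilon n+o(n).
\]
Thus $h_G=0$, and the foliation is ergodic. Virtually polycyclic groups embed in $\GL_d(\Z)$ by the Auslander--Swan theorem \cite[Chapter 5]{Seg}, so (2) is proved.

\subsection{Lamplighter groups}

We argue as for random walks \cite{KV}. Let $G=(\Z/2\Z)\wr Q$, and let $\bar c_n$ be the image of $c_n$ in $Q$. The geodesic flow on the intermediate cover is conservative if and only if its time-one map is.

Suppose that it is conservative. Then almost surely $\bar c_i=e$ for some $i\geq1$. Let $N_n$ be the number of distinct elements among $\bar c_0,\dots,\bar c_n$. Counting each of them at its last occurrence, we find
\[
\int_V N_n\diff m=\sum_{j=0}^n m(\bar c_i\neq e\text{ for }1\leq i\leq j)=o(n).
\]
A neighborhood of fixed radius of $\{\bar c_0,\dots,\bar c_n\}$ is connected in the Cayley graph of $Q$ and contains all the lit lamps of $c_n$. Walking around a spanning tree of this neighborhood shows that $|c_n|_\Sigma=O(N_n)$. So the speed is zero, and the foliation is ergodic.

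Suppose that it is not conservative. Its dissipative part is invariant under the dynamics and under $Q$, so it has full measure by the ergodicity of $m$. Thus $\bar c_n$ almost surely leaves every finite subset of $Q$ for good. It follows that, for almost every $\hx$, the state of the lamp at $e\in Q$ in the $G$-coordinate of $\hf^n\hx$ is eventually constant. By Lemma \ref{lem:section}, its final state is an $\cS$-measurable function of $\hx$. The deck transformation which switches this lamp reverses the final state, so the function is not constant. This proves (3) and completes the proof of Theorem \ref{thm:A}.

\end{document}
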